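\documentclass[a4paper]{report}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{thmcollapse}{Theorem~\ref{thm:collapse}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf A polarised manifold with no stable piece}

\vspace{0.4in}
{\large\bf Abstract}
\end{center}

A polarised manifold without an extremal metric is expected to break up
into pieces which do carry extremal metrics, together with regions which
collapse. We show that the collapsing regions can fill the whole manifold.
We construct a smooth polarised toric variety whose optimal destabilising
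convex function is not affine on any open set, so that its
Harder-Narasimhan decomposition has no piece of positive volume. On this
manifold every sequence of toric metrics minimising the Calabi functional
collapses everywhere. In particular no such sequence converges to an
extremal metric on even one ball.

\chapter*{Introduction}

Calabi~\cite{Cal82} proposed to single out a metric in a K\"ahler class by
minimising the $L^2$-norm of the scalar curvature. The minimisers are the
extremal metrics. For a polarised manifold their existence is now known to
be governed by a uniform version of K-stability (see Chen-Cheng~\cite{CC},
Boucksom-Jonsson~\cite{BJ}, Darvas-Zhang~\cite{DZ} and
Trusiani~\cite{Tru}). When there is no minimiser one can still ask for the
value of the infimum, and for the limit of a minimising sequence.
Donaldson~\cite{Don05} conjectured a formula for the infimum in terms of
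Futaki invariants, and for the recent progress on this we refer to
Xia~\cite{Xia}, Hisamoto~\cite{His} and Li-Wang~\cite{LW}. Our concern is
the second question.

The guiding analogy is the Harder-Narasimhan filtration of a vector
bundle. Donaldson~\cite{Don02} predicted that the polygon of an unstable
toric surface splits into stable polygons, carrying complete extremal
metrics, and parallelograms, over which a circle shrinks.
Sz\'ekelyhidi~\cite{Thesis} put forward the same picture for general
varieties and worked it out on a ruled surface. There the infimum is
realised by two complete extremal manifolds, which for some polarisations
are separated by a collapsing region.

For toric varieties the candidate decomposition was identified
in~\cite{Sz08}. The moment polytope carries a unique optimal destabilising
convex function $\Phi$, and the pieces are the maximal convex sets with
non-empty interior on which $\Phi$ is affine. If $\Phi$ is piecewise linear
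then the pieces are semistable and cover the polytope. Li-Lian-Sheng~\cite{LLS}
showed that $\Phi$ is bounded, and Li-Sheng-Yao~\cite{LSY} that it is
Lipschitz. Whether it is piecewise linear is left open in~\cite{Sz08} and
in~\cite{LSY}.

Even if one gives up piecewise linearity, allows infinitely many pieces and
lets them be singular, the picture still predicts that there is \emph{some}
piece. In other words, minimising the Calabi functional should produce an
extremal metric on some part of the manifold. We show that this weakest
form of the prediction is false.

The example has a very large dimension, which we do not estimate. Its
polarisation is symmetric, and we do not claim that the conclusion survives
a general change of K\"ahler class. The statements about metrics concern
torus invariant ones, as in~\cite{Don02} and~\cite{Sz08}.

\subsection*{Chapter summary}

Our main result is the following.

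\begin{thmmain}
There is a smooth polarised toric variety whose optimal function $\Phi$ is
not affine on any non-empty open subset of the moment polytope.
\end{thmmain}

In Chapter~\ref{chap:unstable} we recall the definition of $\Phi$, and
show what the absence of pieces means for metrics.

\begin{thmcollapse}
Let $X$ be a polarised toric manifold whose optimal function is Lipschitz
and has no pieces, and let $g_j$ be any sequence of toric metrics in the
polarisation class minimising the Calabi functional.
\begin{enumerate}
\item Given $\delta>0$, for all large $j$ one can cut $(X,g_j)$ into parts
of volume less than $\delta$, along finitely many smooth hypersurfaces of
total area less than $\delta$.
\item If $\rho>0$ and the Ricci curvature of $g_j$ is uniformly bounded
below on balls $B(p_j,2\rho)$, then $\Vol B(p_j,\rho)\to0$.
\end{enumerate}
\end{thmcollapse}

\noindent The second statement excludes smooth limits of full dimension,
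and also non-collapsed singular limits with a local lower Ricci bound,
wherever the base points are placed.

In Chapter~\ref{chap:bundles} we construct the manifold. It is a bundle
whose fibre is the toric surface of the regular hexagon, and whose base is
a product of many copies of $\mathbf{P}^1$ and of a toric surface with
sixteen fixed points. We reduce the problem to a weighted one on the
hexagon. As the number of factors grows, the weight concentrates at the
centre, and after rescaling we obtain a rotationally symmetric problem on
the plane.

In Chapter~\ref{chap:ruled} we solve this limiting problem. The solution is
strictly convex on a disc and is a cone outside it. We then deform the cone
into a developable surface adapted to the hexagon, by solving an ordinary
differential equation for its rulings. The delicate point is at the
vertices, where the deformation creates exponentially small creases. We
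compute their sign exactly, and the base is chosen so that they are convex.

Several ingredients have precedents. The weighted Futaki invariant of a
toric bundle appears in~\cite{Thesis}, and bundles of high dimension are
used to produce unstable toric manifolds in~\cite{HSY}. The integration by
parts in Lemma~\ref{lem:product} is that of Zhou-Zhu~\cite{ZZ}. Proving
positivity on convex functions by splitting a measure along line segments
goes back, in this context, to the use of measure majorisation
in~\cite{Thesis} and to the trapezium in~\cite{Sz08}.

\chapter{Unstable toric manifolds}\label{chap:unstable}

The first two sections of this chapter collect what we need about the
optimal function and the Calabi functional, and are essentially known. In
Section~\ref{sec:collapse} we prove the collapsing theorem.

\section{The optimal function}

Let $\Delta\subset\R^n$ be the closed moment polytope of a polarised toric
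manifold $X$. On a facet $\{l=0\}$, where $dl$ is a primitive integral
covector, define a measure $d\sigma$ by $dl\wedge d\sigma=\pm dx$. All
convex functions will be assumed continuous up to the boundary. For a
bounded function $A$ put
\[ \cL_A(f)=\int_{\partial\Delta}f\,d\sigma-\int_\Delta Af\,dx. \]

\begin{defn}
A convex function $\Phi$ on $\Delta$ is \emph{optimal} if
$\cL_{-\Phi}(f)\geq0$ for all convex $f$, and $\cL_{-\Phi}(\Phi)=0$. A
\emph{piece} is a maximal convex set with non-empty interior on which
$\Phi$ is affine.
\end{defn}

If $\Phi$ is optimal, then the functional
$\int_{\partial\Delta}f\,d\sigma+\frac12\int_\Delta f^2\,dx$ exceeds its
value at $\Phi$ by $\cL_{-\Phi}(f)+\frac12\Vert f-\Phi\Vert_{L^2}^2$. So
$\Phi$ is its unique convex minimiser. The function $-\Phi$ is the optimal
density function of~\cite{Sz08}, and in the unstable case $\Phi$ minus its
mean minimises the normalised Futaki invariant. Dilating $\Delta$ by a
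factor $c$ replaces $\Phi(x)$ by $c^{-1}\Phi(x/c)$, so we may work with
polytopes whose vertices are only rational.

\section{The infimum of the Calabi functional}

A toric metric is given by a symplectic potential $u$ on $\Delta$. Write
$\mu:X\to\Delta$ for the moment map and $H=(D^2u)^{-1}$. With the usual
normalisations $|d(f\circ\mu)|^2=H(df,df)$, the volume form pushes forward
to a fixed multiple of $dx$, and the scalar curvature is
$S=-\sum\partial_i\partial_jH^{ij}$. We suppress the fixed multiple. For
smooth $f$ we have Donaldson's formula~\cite{Don02}
\begin{equation}\label{eq:parts}
\cL_S(f)=\int_\Delta\tr(H\,D^2f)\,dx.
\end{equation}
In particular $\cL_S$ is non-negative on convex functions.

Call a convex function normalised if it is non-negative and vanishes at a
fixed interior point. The following is proved in
\cite[Theorems 1.3 and 4.1]{LLS}, building on~\cite{CC}.

\begin{thm}[Li-Lian-Sheng]\label{thm:LLS}
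Let $A$ be a smooth function on $\Delta$ such that $\cL_A$ vanishes on
affine functions. There is a toric metric with $S=A$ if and only if for
some $c>0$ we have $\cL_A(f)\geq c\int_{\partial\Delta}f\,d\sigma$ for all
normalised convex $f$.
\end{thm}

\begin{prop}\label{prop:inf}
Let $\Phi$ be optimal. The infimum of $\Vert S\Vert_{L^2}$ over toric
metrics is $\Vert\Phi\Vert_{L^2}$, and along any minimising sequence
$\cL_{S_j}(\Phi)\to0$.
\end{prop}

\begin{proof}
Since $\int_{\partial\Delta}\Phi\,d\sigma=-\Vert\Phi\Vert^2_{L^2}$, we have
\[ \Vert S\Vert^2_{L^2}-\Vert\Phi\Vert^2_{L^2}
=\Vert S+\Phi\Vert^2_{L^2}+2\cL_S(\Phi). \]
Both terms on the right are non-negative, so it is enough to find metrics
with $S$ uniformly close to $-\Phi$.

Let $S_0$ be the scalar curvature of some toric metric, and let $c$ be the
constant given for it by Theorem~\ref{thm:LLS}. For small $\epsilon>0$ put
$A=\epsilon S_0-(1-\epsilon)\Phi$. Then $\cL_A$ vanishes on affine
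functions, and $\cL_A(f)\geq\epsilon c\int_{\partial\Delta}f\,d\sigma$ for
normalised convex $f$. Such $f$ also satisfy
$\int_\Delta f\,dx\leq C\int_{\partial\Delta}f\,d\sigma$. Hence
Theorem~\ref{thm:LLS} applies to any smooth $A'$ such that $A'-A$ is
sufficiently small in the uniform norm and is orthogonal to the affine
functions.
\end{proof}

Donaldson's lower bound~\cite{Don05}, applied to rational piecewise linear
approximations of $\Phi$, shows that the infimum over all K\"ahler metrics
in the class is the same.

\section{Collapsing}\label{sec:collapse}

\begin{thm}\label{thm:collapse}
Let $X$ be a polarised toric manifold whose optimal function is Lipschitz
and has no pieces, and let $g_j$ be any sequence of toric metrics in the
polarisation class minimising the Calabi functional.
\begin{enumerate}
\item Given $\delta>0$, for all large $j$ one can cut $(X,g_j)$ into parts
of volume less than $\delta$, along finitely many smooth hypersurfaces of
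total area less than $\delta$.
\item If $\rho>0$ and the Ricci curvature of $g_j$ is uniformly bounded
below on balls $B(p_j,2\rho)$, then $\Vol B(p_j,\rho)\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\xi\in\R^n$ the set $\{\nabla\Phi=\xi\}$ lies in the convex set where
$\Phi-\langle\xi,x\rangle$ is minimal. This has empty interior, hence
measure zero. So the compactly supported measure $(\nabla\Phi)_*dx$ has no
atoms, and therefore
\[ \tau(\eta):=\sup_\xi\,\bigl|\{|\nabla\Phi-\xi|\leq\eta\}\bigr|\to0
\quad\text{as }\eta\to0. \]

Extend $\Phi$ to a Lipschitz convex function on $\R^n$. By
Proposition~\ref{prop:inf} we can choose mollifications $\Phi_j$ such that
$\cL_{S_j}(\Phi_j)\to0$ and $\nabla\Phi_j\to\nabla\Phi$ in $L^1(\Delta)$.
Let $W_j=(\nabla\Phi_j)\circ\mu_j:X\to\R^n$. Then
\begin{equation}\label{eq:spread}
\limsup_{j\to\infty}\,\sup_\xi\,\Vol\{|W_j-\xi|\leq\eta\}\leq\tau(2\eta).
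\end{equation}
On the other hand, since $D^2\Phi_j\geq0$,
\[ |dW_j|^2=\tr\bigl(H_j(D^2\Phi_j)^2\bigr)
\leq\tr(D^2\Phi_j)\,\tr(H_jD^2\Phi_j). \]
The integral of $\tr(D^2\Phi_j)$ over $\Delta$ is bounded, by the
divergence theorem and the Lipschitz bound. So (\ref{eq:parts}) and the
Cauchy-Schwarz inequality give
\begin{equation}\label{eq:gradient}
\int_X|dW_j|\to0.
\end{equation}

For the first statement fix $\eta$ with $\tau(2\sqrt n\,\eta)<\delta$. By
Sard's theorem and the coarea formula, we can translate the cubical grid of
mesh $\eta$ in $\R^n$ so that the preimages of its hyperplanes under $W_j$
are smooth, with total area at most $2n\eta^{-1}\int_X|dW_j|$. Each
component of the complement is mapped into one cube. Now apply
(\ref{eq:spread}) and (\ref{eq:gradient}).

For the second statement let $\xi_j$ be the mean of $W_j$ on
$B_j=B(p_j,\rho)$. The lower bound on the Ricci curvature gives the
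Poincar\'e inequality
\[ \int_{B_j}|W_j-\xi_j|\leq C\int_{B(p_j,2\rho)}|dW_j| \]
with $C$ independent of $j$, for instance by the segment inequality of
Cheeger-Colding~\cite{ChCo}. For each $\eta>0$, the part of $B_j$ where
$|W_j-\xi_j|>\eta$ therefore has volume tending to zero. By
(\ref{eq:spread}) we get $\limsup\Vol B_j\leq\tau(2\eta)$, and we let
$\eta\to0$.
\end{proof}

A toric solution of the Calabi flow which exists for all time minimises
the Calabi functional~\cite{Sz08}, so the theorem applies to any such
solution.

\chapter{Toric bundles}\label{chap:bundles}

In Section~\ref{sec:reduction} we consider polytopes which project onto a
polygon, and give a criterion for the optimal function to be pulled back
from the polygon. It is important that the constant in this criterion does
not depend on the dimension. In Section~\ref{sec:example} we define our
polytopes, and in Section~\ref{sec:rescale} we study them as the dimension
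tends to infinity.

\section{Reduction to a polygon}\label{sec:reduction}

For a Delzant polytope $Q$ write $R_Q=\sigma(\partial Q)/|Q|$. This is
additive under products. Suppose that $Q\subset\R^m$ is centrally
symmetric. Taking the centre as the origin, write
$Q=\{\langle\nu_i,z\rangle\leq h_i\}$ with primitive normals $\nu_i$, let
$h=\max h_i$, and define
\[ \kappa(Q)=\frac{m+1}{h}-R_Q. \]

\begin{lem}\label{lem:product}
Let $Q$ be a product of centrally symmetric Delzant polytopes $Q_a$ with
$\kappa(Q_a)\geq\kappa>0$, and let $o$ be its centre. Then for convex $f$,
\[ \int_{\partial Q}f\,d\sigma-R_Q\int_Qf\,dz
\geq\kappa\int_Q\bigl(f-f(o)\bigr)\,dz. \]
\end{lem}

\begin{proof}
We may assume that $o=0$ and that $f$ is smooth. Since
$f-f(0)\leq z\cdot\nabla f$, it is enough to prove
\begin{equation}\label{eq:radial}
\int_{\partial Q}f\,d\sigma-R_Q\int_Qf\,dz\geq\kappa\int_Qz\cdot\nabla f\,dz.
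\end{equation}
By Fubini's theorem both sides are sums over the factors, so we may assume
that there is one factor, of dimension $m$. By symmetry neither side
changes when we add an affine function to $f$. So let $f\geq f(0)=0$, and
hence $0\leq f\leq z\cdot\nabla f$. The divergence theorem gives
\[ \int_Q(mf+z\cdot\nabla f)\,dz
=\sum_ih_i\int_{\{\langle\nu_i,z\rangle=h_i\}\cap Q}f\,d\sigma
\leq h\int_{\partial Q}f\,d\sigma. \]
The same computation with the function $1$ shows that $R_Q\geq m/h$. So the
left side of (\ref{eq:radial}) is at least
\[ \frac1h\int_Qz\cdot\nabla f\,dz-\Bigl(R_Q-\frac mh\Bigr)\int_Qf\,dz
\geq\kappa(Q)\int_Qz\cdot\nabla f\,dz. \qedhere \]
\end{proof}

Let $P\subset\R^2$ be a Delzant polygon. For $x\in P$ let $Q(x)$ be a
product as in the lemma, with $\kappa$ independent of $x$. Suppose that the
normal fan of $Q(x)$ is constant, and that its support numbers are affine
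functions of $x$ with integral linear parts. Then
\[ \Delta=\{(x,z)\,:\,x\in P,\ z\in Q(x)\} \]
is a Delzant polytope, because at each vertex the matrix of normals is
block triangular with unimodular diagonal blocks. The centre $o(x)$ of
$Q(x)$ is an affine function of $x$. Put
\[ v(x)=|Q(x)|,\qquad R(x)=R_{Q(x)}. \]

\begin{prop}\label{prop:reduce}
Let $\Phi$ be a convex function on $P$ with $R+\Phi\geq-\kappa$, and
consider the signed measure
\[ \nu=(R+\Phi)\,v\,dx+v\,d\sigma \]
on $P$. Suppose that $\int f\,d\nu\geq0$ for all convex $f$ on $P$, and
that $\int\Phi\,d\nu=0$. Then the pullback of $\Phi$ is the optimal
function of $\Delta$.
\end{prop}

\begin{proof}
Let $f$ be convex on $\Delta$. Write $\bar f(x)$ for its mean over $Q(x)$,
and let $f_0(x)=f(x,o(x))$. Then $f_0$ is convex and $\bar f\geq f_0$. The
boundary measure of $\Delta$ is $d\sigma_P\,dz$ over $\partial P$, and
$dx\,d\sigma_{Q(x)}$ on the other facets. Lemma~\ref{lem:product} gives
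\begin{align*}
\cL_{-\Phi}(f)&\geq\int\bar f\,d\nu+\kappa\int_P(\bar f-f_0)\,v\,dx\\
&=\int f_0\,d\nu+\int(\bar f-f_0)\,(d\nu+\kappa v\,dx)\geq0.
\end{align*}
Finally $\cL_{-\Phi}(\Phi)=\int\Phi\,d\nu=0$.
\end{proof}

\section{The polytopes}\label{sec:example}

We use two kinds of factors. The first is an interval of length $l\leq3$,
for which $R_Q=\kappa(Q)=2/l\geq2/3$. Note that $R_Q$ is a convex function
of $l$.

The second is a family of polygons for which $R_Q$ is concave. For
$1\leq T\leq3$ let $Q_T\subset\R^2$ be defined by
\[ |z_2|\leq7,\qquad \pm z_1+jz_2\leq12+\frac T2+j^2\quad(j=-3,\ldots,3). \]
The edges with normals $(\pm1,j)$ lie over $2j-1\leq z_2\leq2j+1$, and the
two horizontal edges have length $T$. So $Q_T$ is a centrally symmetric
Delzant polygon with sixteen edges, and $\sigma(\partial Q_T)=28+2T$. Its
width at height $2j$ is $24+T-2j^2$. Hence
\[ |Q_T|=14(16+T),\qquad R_{Q_T}=\frac17-\frac{2}{7(16+T)}. \]
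Since $h=21+T/2$, we have $\kappa(Q_T)\geq\frac2{15}-\frac{17}{133}>0$. We
take this last number as $\kappa$.

Let $P$ be the hexagon $\{|\ell_1|,|\ell_2|,|\ell_3|\leq1\}$, where
$\ell_1=x_1$, $\ell_2=x_2$ and $\ell_3=x_1+x_2$. The construction depends
on a rational number $1<k<2$ and on positive integers $b$ and $d$, which
will be chosen in this order. Put
\[ K=18,\qquad N_0=\frac{7K^3}{k^3},\qquad N=N_0d+b, \]
where we only use those $d$ for which $N$ is an integer. For each of the six
forms $\ell=\pm\ell_1,\pm\ell_2,\pm\ell_3$ take
\begin{itemize}
\item $d$ copies of the interval $[0,k+\ell(x)]$,
\item $N$ copies of the polygon $Q_{2+\ell(x)}$, translated by
$(\ell(x)/2,0)$.
\end{itemize}
Let $Q(x)$ be the product of all of these. The translation makes the linear
parts of the support numbers integral, so we are in the situation of
Section~\ref{sec:reduction}. We obtain a Delzant polytope $\Delta$ of
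dimension $2+6d+12N$ with rational vertices.

From now on we use the Euclidean structure on $\R^2$ in which the $\ell_j$
have unit length, so that $P$ is a regular hexagon with inradius $1$. The
measures $dx$ and $d\sigma$ are then the same constant multiple of area and
arc length, and we drop this constant. The functions $v$ and $R$ are
invariant under the twelve symmetries of $P$.

The factors belonging to $\pm\ell_j$ contribute
\[ \frac{4dk}{k^2-\ell_j^2}+\frac{2N}7-\frac{4N}{7}\,\frac{K}{K^2-\ell_j^2} \]
to $R$. The constant $N_0$ is chosen so that the terms quadratic in
$\ell_j$ cancel when $b=0$. We find
\[ R=R(0)+d\,R_1-b\,R_2,\qquad v=v(0)\exp(-d\,V_1-b\,V_2), \]
where, with sums over $j=1,2,3$,
\begin{align*}
R_1&=\frac4{k^3}\sum\ell_j^4\Bigl(\frac1{k^2-\ell_j^2}-\frac1{K^2-\ell_j^2}\Bigr),
&R_2&=\frac4{7K}\sum\frac{\ell_j^2}{K^2-\ell_j^2},\\
V_1&=-\sum\log\Bigl(1-\frac{\ell_j^2}{k^2}\Bigr)+N_0V_2,
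&V_2&=-\sum\log\Bigl(1-\frac{\ell_j^2}{K^2}\Bigr).
\end{align*}
At a vertex $x_*$ of $P$ the numbers $|\ell_j|$ are $1,1,0$, so
\begin{equation}\label{eq:k}
(R_1-x\cdot\nabla V_1)(x_*)=\frac{8k^{-3}-4}{k^2-1}-\frac{8k^{-3}+4N_0}{K^2-1}.
\end{equation}
This tends to $+\infty$ as $k\to1$. \emph{We fix $k$ such that
(\ref{eq:k}) is positive.}

The summands in $R_1,R_2,V_1,V_2$ are power series in $\ell_j^2$ with
non-negative coefficients. Moreover $\sum\ell_j^2=\frac32|x|^2$ and
$\sum\ell_j^4=\frac98|x|^4$. So there are positive constants
$c_1,c_2,\gamma$, depending only on $k$, such that
\begin{equation}\label{eq:taylor}
\begin{gathered}
R_1=c_1|x|^4+O(|x|^6),\qquad R_2=c_2|x|^2+O(|x|^4),\\
V_1=\gamma|x|^2+O(|x|^4),
\end{gathered}
\end{equation}
and the remainders are non-negative on the interior of $kP$.

\section{Rescaling}\label{sec:rescale}

Fix $b$ for the moment. Let $\Lambda=\sqrt d$ and $y=\Lambda x$, and define
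\[ w(y)=\frac{v(x)}{v(0)},\qquad F(y)=-\frac d{c_1}\bigl(R(x)-R(0)\bigr),
\qquad\lambda=\frac{d\Lambda}{c_1},\qquad a=\frac{bc_2}{c_1}. \]
We look for $\Phi$ in the form
\begin{equation}\label{eq:Phi}
\Phi(x)=-R(0)+\frac{c_1}{d}\,\phi(y),\qquad\text{so that}\quad
R+\Phi=\frac{c_1}d(\phi-F).
\end{equation}
Up to a positive factor the measure in Proposition~\ref{prop:reduce}
becomes the measure
\begin{equation}\label{eq:nu}
\nu=(\phi-F)\,w\,dy+\lambda w\,d\sigma
\end{equation}
on $\Lambda P$, where $d\sigma$ is arc length on the boundary.

\begin{lem}\label{lem:est}
Fix $1<k'<k$. The following hold on $k'\Lambda P$ for large $d$, with
positive constants independent of $d$.
\begin{enumerate}
\item As $d\to\infty$ we have $w\to e^{-\gamma|y|^2}$ and
$F\to a|y|^2-|y|^4$ smoothly on compact sets. Also
\[ |\nabla^iw|\leq C_i(1+|y|)^ie^{-\gamma|y|^2},\qquad
|\nabla^iF|\leq C_i(1+|y|)^4. \]
\item $F\leq C|y|^2-|y|^4$.
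\item At the vertices of $\Lambda P$ we have
$-F+\lambda\Lambda^{-1}\,y\cdot\nabla\log w\geq c\,d^2$.
\end{enumerate}
\end{lem}

\begin{proof}
If $f$ is smooth on $k'P$ and vanishes to order $p$ at the origin, then
$\Lambda^pf(y/\Lambda)$ converges smoothly on compact sets to the term of
degree $p$ in its Taylor series. Its derivatives of order $i$ are bounded
by $C_i(1+|y|)^{\max(p-i,0)}$. The first two statements follow from this
and (\ref{eq:taylor}). The expression in the third is $d^2/c_1$ times
(\ref{eq:k}), plus $O(d)$.
\end{proof}

\chapter{Ruled convex functions}\label{chap:ruled}

We now construct a convex function $\phi$ such that the measure
(\ref{eq:nu}) is non-negative on convex functions and vanishes on $\phi$.
Near the origin we take $\phi=F$, so that $\nu$ is zero there. The rest of
the hexagon will be swept out by line segments on which $\phi$ is affine.
Section~\ref{sec:model} treats the limit $d=\infty$. In
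Section~\ref{sec:ode} we find the segments for large $d$, and in
Section~\ref{sec:vertex} we check convexity at the vertices. The proof is
completed in Section~\ref{sec:proof}.

\section{The rotationally symmetric model}\label{sec:model}

We will use the following standard fact twice.

\begin{lem}\label{lem:sign}
Suppose that a signed measure $\nu$ on an interval annihilates affine
functions, is non-positive on a subinterval $[r_1,r_2]$ and is non-negative
elsewhere. Then $\int f\,d\nu\geq0$ for all integrable convex $f$. The
inequality is strict if $f$ is strictly convex and $\nu$ is not supported
on $\{r_1,r_2\}$.
\end{lem}

\begin{proof}
Subtract from $f$ the affine function which agrees with it at $r_1$ and
$r_2$. The difference has the same sign as $\nu$.
\end{proof}

\begin{prop}\label{prop:model}
For all sufficiently large $a$ there are $\alpha_0\in\R$ and $\beta_0>0$
such that the polynomial $p_0(s)=\alpha_0+\beta_0s-as^2+s^4$ has the
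following properties.
\begin{enumerate}
\item It has one negative root and three positive roots $r<r_1<r_2$.
\item The integral $\int_r^\infty s^ip_0(s)e^{-\gamma s^2}ds$ is zero for
$i=1,2$ and is positive for $i=0$.
\item $a>6r^2$.
\end{enumerate}
\end{prop}

\begin{proof}
We first fix $r>0$, and consider the three linear conditions
\[ p(r)=0,\qquad\int_r^\infty s\,p(s)e^{-\gamma s^2}ds
=\int_r^\infty s^2p(s)e^{-\gamma s^2}ds=0 \]
on a polynomial $p$. A non-zero solution changes sign at least twice on
$(r,\infty)$, since otherwise its product with a suitable non-zero affine
function would be non-negative there. So it has at least three roots. In
particular there is no non-zero solution of degree at most two. It follows
that there is a unique solution of the form
$p_0=\alpha_0+\beta_0s-as^2+s^4$, and it depends continuously on $r$.

This $p_0$ has roots $r<r_1<r_2$, and the fourth root is negative because
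the sum of the roots is zero. By Rolle's theorem $p_0''=12s^2-2a$ vanishes
somewhere in $(r,r_2)$, so $a>6r^2$. Since $p_0'(r)>0$, we get
$\beta_0=p_0'(r)+2ar-4r^3>0$. The positivity for $i=0$ follows from
Lemma~\ref{lem:sign}, applied to the measure $s\,p_0e^{-\gamma s^2}ds$ on
$[r,\infty)$ and the function $1/s$. Finally $a$ is continuous in $r$ and
tends to infinity with $r$, so it takes all sufficiently large values.
\end{proof}

\emph{We fix $b$ so large that the proposition applies to $a=bc_2/c_1$.}
The model for $\phi$ is the function equal to $a|y|^2-|y|^4$ for
$|y|\leq r$, and to $\alpha_0+\beta_0|y|$ for $|y|\geq r$. Only $d$ remains
to be chosen.

\section{The equation for the rulings}\label{sec:ode}

Choose orthonormal coordinates in which one edge of $\Lambda P$ lies on the
line $y_1=\Lambda$. The sector $\Sigma=\{0\leq\arg y\leq\pi/6\}$ is a
fundamental domain for the symmetry group. Its sides pass through the
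midpoint of this edge and through a vertex. Write
\[ e=(\cos\theta,\sin\theta),\qquad e^\perp=(-\sin\theta,\cos\theta). \]
We describe a line together with an affine function on it by four numbers
$(\theta,q,\alpha,\beta)$. The line is $Y(s)=se+qe^\perp$, and the function
is $\alpha+\beta s$. We let $\theta\in[0,\pi/6]$, and let
$(q,\alpha,\beta)$ range over a small closed ball $U$ around
$(0,\alpha_0,\beta_0)$, independent of $d$. The line meets $y_1=\Lambda$ at
\[ s_1=\frac{\Lambda+q\sin\theta}{\cos\theta}. \]
The segment $Y([0,s_1])$ lies within a bounded distance of $\Lambda P$, so
Lemma~\ref{lem:est} applies along it. Put
\[ p(s)=\alpha+\beta s-F(Y(s)). \]

If $U$ is small and $d$ is large, then $p$ has exactly three zeros in
$[r/2,s_1]$, and these are simple and close to $r,r_1,r_2$. Indeed by
Lemma~\ref{lem:est}(2) the function $p$ is positive beyond some fixed value
of $s$, and up to that value it is $C^1$-close to $p_0$. Let $s_0$ be the
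zero close to $r$, which is a smooth function of the four parameters. Then
\begin{equation}\label{eq:signs}
p<0\text{ on }[r/2,s_0),\quad\text{and $p$ has signs $+,-,+$ on }(s_0,s_1].
\end{equation}

Consider the signed measure on $[s_0,s_1]$ given by
\[ \omega=p(s)\,w(Y(s))\,ds+\frac{\lambda\,w(Y(s_1))}{\cos\theta}\,\delta_{s_1}, \]
and its moments $M_i=\int s^i\,d\omega$ for $i=0,1,2$. By
Lemma~\ref{lem:est}(1), each term arising from the endpoint $s_1$ in $M_i$
or in one of its derivatives is bounded by a power of $d$ times
$e^{-\gamma d}$. Dominated convergence then shows that as $d\to\infty$ the
$M_i$ converge in $C^\infty([0,\pi/6]\times U)$ to
\[ M_i^\infty=\int_{s_0}^\infty s^i
\bigl(\alpha+\beta s-a(s^2+q^2)+(s^2+q^2)^2\bigr)e^{-\gamma(s^2+q^2)}\,ds. \]
Here $s_0$ is the zero of the integrand close to $r$. The functions
$M_i^\infty$ are independent of $\theta$ and even in $q$. At the centre of
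$U$ we have $M_0^\infty>0$ and $M_1^\infty=M_2^\infty=0$. After shrinking
$U$ we can therefore define
\[ t=-\frac{M_1}{M_0},\qquad G=M_2-\frac{M_1^2}{M_0}. \]

\begin{prop}\label{prop:ode}
For large $d$ there are smooth functions $q,\alpha,\beta$ of
$\theta\in[0,\pi/6]$ with $q(0)=q(\pi/6)=0$, such that
\begin{equation}\label{eq:ode}
q'=t,\qquad G=0,\qquad\alpha'=\beta'q'-\beta q.
\end{equation}
As $d\to\infty$ they converge in $C^\infty$ to the constants
$0,\alpha_0,\beta_0$.
\end{prop}

The first two equations say that the measure $(s+q')\,\omega$ annihilates
affine functions of $s$. The third will make the resulting ruled surface
developable.

\begin{proof}
Let $I_i=\int_r^\infty s^ie^{-\gamma s^2}ds$. Since the integrand of
$M_i^\infty$ vanishes at $s_0$, at the centre of $U$ we have
\[ \partial_qM_i^\infty=0,\qquad\partial_\alpha M_i^\infty=I_i,\qquad
\partial_\beta M_i^\infty=I_{i+1}. \]
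At this point $G^\infty$ vanishes and has the same differential as
$M_2^\infty$. As $I_3>0$, for large $d$ we can solve $G=0$ in the form
$\beta=B(\theta,q,\alpha)$, for $(q,\alpha)$ in a fixed neighbourhood of
$(0,\alpha_0)$. The functions $B$ converge smoothly to a limit which is
independent of $\theta$. Substituting, (\ref{eq:ode}) becomes
\begin{equation}\label{eq:system}
q'=t,\qquad\alpha'=\frac{t(B_\theta+tB_q)-Bq}{1-tB_\alpha},
\end{equation}
and the right hand sides converge smoothly near $(0,\alpha_0)$ as
$d\to\infty$.

For $d=\infty$ the point $(0,\alpha_0)$ is an equilibrium. There $t=0$,
$B_\theta=B_q=0$ and $B_\alpha=-I_2/I_3$, so the linearised system is
\[ \dot q'=-c\,\dot\alpha,\qquad\dot\alpha'=-\beta_0\,\dot q,
\qquad\text{where }c=\frac{I_1I_3-I_2^2}{I_3M_0^\infty}. \]
By the Cauchy-Schwarz inequality $c>0$. The solution with $\dot q(0)=0$ and
$\dot\alpha(0)=1$ has $\dot q$ equal to a non-zero multiple of
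$\sinh(\sqrt{c\beta_0}\,\theta)$, which does not vanish at $\pi/6$.

Now solve (\ref{eq:system}) with $q(0)=0$, and regard $q(\pi/6)$ as a
function of $\alpha(0)$. For $d=\infty$ this function has a simple zero at
$\alpha_0$. So for large $d$ it has a zero, which tends to $\alpha_0$. The
smooth convergence of the corresponding solutions follows from
(\ref{eq:system}).
\end{proof}

\section{Convexity at the vertices}\label{sec:vertex}

We will see that $\beta'$ is the slope of $\phi$ across the rulings. Its
sign on the sides of $\Sigma$ decides whether $\phi$ stays convex when we
extend it by reflection. Since $\beta'=0$ in the limit, this sign cannot be
read off from the model.

\begin{prop}\label{prop:vertex}
For large $d$ the solution in Proposition~\ref{prop:ode} satisfies
$\beta'(0)=0$ and $\beta'(\pi/6)<0$.
\end{prop}

\begin{proof}
Let $\theta$ be $0$ or $\pi/6$, so that $q=0$ and $\alpha'=t\beta'$. Write
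$Z=\partial_\theta+t\,\partial_q$. Differentiating $G=0$ along the solution
gives
\begin{equation}\label{eq:diffG}
(G_\beta+tG_\alpha)\,\beta'=-ZG.
\end{equation}
We have $G=\int(s+t)^2\,d\omega$, and $t$ is the critical point of the
function $\xi\mapsto\int(s+\xi)^2\,d\omega$. So in computing first
derivatives of $G$ we may treat $t$ as a constant. We may also ignore the
variation of $s_0$, because $p(s_0)=0$. In particular
\[ G_\beta+tG_\alpha=\int_{s_0}^{s_1}(s+t)^3w\,ds>0. \]

For fixed $s$ we have $ZY=(s+t)e^\perp$. The line is an axis of symmetry of
$w$ and $F$, so their derivatives in the direction $e^\perp$ vanish along
it. Thus only the variations of $s_1$ and of $1/\cos\theta$ contribute to
$ZG$. Writing $J=s_1+t$, these are
\[ Zs_1=J\tan\theta,\qquad
Z\Bigl(\frac1{\cos\theta}\Bigr)=\frac{\tan\theta}{\cos\theta}. \]
Differentiating
\[ G=\int_{s_0}^{s_1}(s+t)^2p\,w\,ds+\frac{\lambda}{\cos\theta}(s_1+t)^2w(Y(s_1)), \]
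we obtain
\[ ZG=\tan\theta\cdot J^2w\Bigl[Jp+\frac\lambda{\cos\theta}
\bigl(3+J\,\partial_s\log w\bigr)\Bigr], \]
where everything is evaluated at $s=s_1$.

For $\theta=0$ this is zero. For $\theta=\pi/6$ the point $y=Y(s_1)=s_1e$
is a vertex of $\Lambda P$, and $1/\cos\theta=s_1/\Lambda$. The bracket is
then greater than
\[ J\Bigl(\alpha+\beta s_1-F+\frac\lambda\Lambda\,y\cdot\nabla\log w\Bigr), \]
which is positive for large $d$ by Lemma~\ref{lem:est}(3). The result
follows from (\ref{eq:diffG}).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{thm}\label{thm:main}
There is a smooth polarised toric variety whose optimal function $\Phi$ is
not affine on any non-empty open subset of the moment polytope.
\end{thm}

\begin{proof}
We show that for large $d$ the polytope $\Delta$ of
Section~\ref{sec:example} has this property. A dilation then makes its
vertices integral. Let $q,\alpha,\beta$ be given by
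Proposition~\ref{prop:ode}, and let $Y(\theta,s)=se+q(\theta)e^\perp$.

\emph{The ruled function.} For $\rho\geq2r/3$, the half-line
$\{Y(\theta,s):s>0\}$ meets the circle $|y|=\rho$ at the polar angle
$\theta+\arcsin(q(\theta)/\rho)$. Since $q$ is $C^1$-small and vanishes at
both ends, this is a diffeomorphism of $[0,\pi/6]$. So $(\theta,s)$ are
coordinates on $\Sigma\cap\{|y|\geq2r/3\}$, and on this set $s>r/2$. We have
\begin{equation}\label{eq:frame}
\partial_sY=e,\qquad\partial_\theta Y=(s+q')e^\perp-qe,
\end{equation}
with $s+q'>0$.

Define $\psi(Y(\theta,s))=\alpha(\theta)+\beta(\theta)s$. By the third
equation in (\ref{eq:ode}), its $\theta$-derivative is
$\beta'(s+q')-\beta q$. Comparing with (\ref{eq:frame}) we get
\begin{equation}\label{eq:hess}
\nabla\psi=\beta e+\beta'e^\perp,\qquad
D^2\psi=\frac{\beta+\beta''}{s+q'}\;e^\perp\otimes e^\perp.
\end{equation}
Since $\beta+\beta''\to\beta_0>0$, the Hessian is non-negative and nowhere
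zero for large $d$.

Extend $\psi$ to a continuous function on $\{|y|\geq2r/3\}$ by reflections.
On crossing the ray $\theta=0$ its normal derivative jumps by $2\beta'(0)$,
and on crossing $\theta=\pi/6$ it jumps by $-2\beta'(\pi/6)$. Both jumps
are non-negative by Proposition~\ref{prop:vertex}. So the distributional
Hessian of $\psi$ is non-negative, and $\psi$ is locally convex.

\emph{The core.} The arc $s=s_0$ and its reflections form a closed curve,
which converges to the circle $|y|=r$. On $\Lambda P$ define $\phi=F$ inside
this curve and $\phi=\psi$ outside it. Fix $0<\eta<r/3$ with $r+\eta<r_1$
and $6(r+\eta)^2<a$. The Hessian of $a|y|^2-|y|^4$ has eigenvalues
$2a-12|y|^2$ and $2a-4|y|^2$, so for large $d$ we have $D^2F>0$ on
$\{|y|\leq r+\eta\}$. By (\ref{eq:signs}), on the annulus
$r-\eta<|y|<r+\eta$ we have $\phi=\max(F,\psi)$. Thus $\phi$ is locally
convex, hence convex. It is Lipschitz, and away from finitely many curves
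it is smooth with non-zero Hessian. So it is not affine on any open set.

\emph{Optimality.} The measure $\nu$ in (\ref{eq:nu}) vanishes inside the
curve. Outside it, in the sector $\Sigma$, we have $\phi-F=p$, and
(\ref{eq:frame}) gives $dy=(s+q')\,ds\,d\theta$. The velocity of the
boundary point $Y(\theta,s_1)$ is parallel to the $y_2$-axis, and its
component along $e^\perp$ is $s_1+q'$. Hence
$d\sigma=(s_1+q')\,d\theta/\cos\theta$. For continuous $f$ it follows that
\[ \int_\Sigma f\,d\nu=\int_0^{\pi/6}
\Bigl(\int f(Y(\theta,s))\,(s+q')\,d\omega(s)\Bigr)d\theta. \]
By (\ref{eq:ode}) and (\ref{eq:signs}), each measure $(s+q')\,\omega$
satisfies the hypotheses of Lemma~\ref{lem:sign}. So the inner integral is
non-negative if $f$ is convex. It is zero if $f=\phi$, which is affine in
$s$. Adding over the twelve sectors, we get $\int f\,d\nu\geq0$ for all
convex $f$, and $\int\phi\,d\nu=0$.

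Define $\Phi$ by (\ref{eq:Phi}). By Lemma~\ref{lem:est}(2) the function
$\phi-F$ is bounded below independently of $d$, so $R+\Phi\geq-C/d$. Since
$\kappa$ does not depend on $d$, we have $R+\Phi\geq-\kappa$ for large $d$.
Proposition~\ref{prop:reduce} now shows that the pullback of $\Phi$ is the
optimal function of $\Delta$. It is not affine on any open set, because
$\phi$ is not.
\end{proof}

The function we have constructed is Lipschitz, so both conclusions of
Theorem~\ref{thm:collapse} hold on this manifold.

\end{document}
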